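# Finite-time singularities of the Willmore flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Willmore flow of closed surfaces in $\mathbb R^3$ can become singular in finite time. This happens in every genus, and for an open set of immersed spheres. It also happens for embedded spheres and tori of revolution with energy arbitrarily close to $8\pi$, and for embedded tori with energy arbitrarily close to the minimum $2\pi^2$. The energy bounds for spheres, tori of revolution and tori are optimal.

## 1. Introduction

Let $f:M\to\mathbb R^3$ be a smooth immersion of a closed connected oriented surface. Let $\nu$ be its normal, $A$ its second fundamental form, $A^\circ$ the trace-free part and $H=\operatorname{tr}A$. Put
$$\mathcal W(f)=\tfrac14\int H^2\,d\mu,\qquad G=\Delta H+|A^\circ|^2H,\qquad \|G\|=\|G\|_{L^2(\mu)}.$$
The Willmore flow is $\partial_tf=-G\nu$, and along it $\frac d{dt}\mathcal W=-\frac12\|G\|^2$. There is a unique smooth solution on a maximal interval $[0,T(f))$. If $T(f)<\infty$, the curvature concentrates at time $T(f)$ [KS2].

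**Previous results.** The flow is global and converges for spheres with $\mathcal W\le8\pi$ (Kuwert–Schätzle [KS3]). The same holds for tori of revolution with $\mathcal W\le 8\pi$ (Dall'Acqua–Müller–Schätzle–Spener [DMSS]).

In 2002 Mayer and Simonett [MS] gave numerical evidence for finite-time singularities. Blatt [Bl1] and [DMSS] found spheres and tori of revolution, with energy just above $8\pi$, whose flows cannot converge. Their arguments do not decide whether $T$ is finite, and neither do the later studies [DMRS, MBS]. Finite-time singularities are known for different flows, in which area or volume terms are added to the energy [MW, Bl2]. To my knowledge, no closed surface with $T(f)<\infty$ was known.

**New results.**

**Theorem 1.** Let $g\ge0$ and $\varepsilon,\tau>0$. There is an immersed surface of genus $g$ with area within $\varepsilon$ of $8\pi$, with $\mathcal W<8\pi+\varepsilon$, and with $T\le\tau$. For $g=0$ this holds for every immersion in a nonempty $C^2$-open set.

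**Theorem 2.** For every $\varepsilon>0$ there is an embedded torus with $\mathcal W<2\pi^2+\varepsilon$ and $T<\infty$. It stays embedded on $[0,T)$.

**Theorem 3.** For every $\varepsilon>0$ there are an embedded sphere of revolution and an embedded torus of revolution with $\mathcal W<8\pi+\varepsilon$ and $T<\infty$.

Together with [KS3], [DMSS] and the Marques–Neves theorem [MN], these results determine the thresholds for global existence.

**Corollary.** The infimum of $\mathcal W(f)$ over all $f$ with $T(f)<\infty$ is $8\pi$ for spheres, $8\pi$ for tori of revolution, and $2\pi^2$ for tori.

We do not determine blow-up rates, or the lifespan of the particular examples in [MS, Bl1].

**Method.** Mandel [Ma], building on Langer–Singer [LS], gave explicit formulas for all stationary surfaces of revolution. His formulas are organised by the first integrals of translation and dilation, and they exhibit the degeneration to a catenoid. We use these two conservation laws away from equilibrium and without rotational symmetry. If the flow survives, $\|G\|$ is small at most times. The conservation laws then constrain the surface near a small neck or handle, and we choose initial data for which the constraint cannot be met.

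Obtaining finite-time blow-up from a no-neck theorem is an idea from harmonic and biharmonic map flows [QT, LiuY]. For neck analysis of exact Willmore surfaces see [BR, LiY]. The role of the mode $y\log|y|$ in §3 is known from Li–Yin [LiY], who exclude it when the rotational residue vanishes. That residue need not vanish here, and we use the sign of the dilation flux instead.

## 2. Tools

We write $x=(y,z)\in\mathbb R^2\times\mathbb R$, with polar coordinates $(r,\theta)$ for $y$. The area measure and its image in $\mathbb R^3$ are both denoted $\mu$. All closed surfaces below have fixed genus and $\mathcal W\le9\pi$. By Gauss–Bonnet,
$$\int|A^\circ|^2=2\mathcal W+8\pi(g-1),\qquad \int|A|^2=4\mathcal W+8\pi(g-1).$$
The measure $|A^\circ|^2d\mu$ is Möbius invariant. By uniqueness, the flow preserves Euclidean symmetries. We pass to subsequences freely and often omit the sequence index $j$.

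### 2.1. Area ratios

Surfaces with $\mathcal W<8\pi$ are embedded [LY]. Simon's monotonicity formula [Si] gives $\mu(B_\rho(x))\le C\rho^2$. It also gives $\mu(B_\rho(x))\ge c\rho^2$ if $x\in f(M)$ and $f(M)\not\subset B_\rho(x)$. For the latter, take many disjoint balls centred on the surface and apply the formula in one where $\int H^2$ is small.

Hence weak convergence $\mu_j\to\mu\neq0$ implies local Hausdorff convergence $f_j(M)\to\operatorname{spt}\mu$.

### 2.2. Regularity and compactness

By [KS1, Theorem 2.10], there is $\varepsilon_0>0$ such that $\int_{B_\rho}|A|^2<\varepsilon_0$ implies
$$\rho^2\sup_{B_{\rho/2}}|A|^2\le C\big(\rho^2\|G\|+\|A\|_{L^2(B_\rho)}\big)\|A\|_{L^2(B_\rho)}.\tag{2.1}$$
For the graph of $u$ with $\|u\|_{C^2(\Omega)}\le1$, and $\Omega'\Subset\Omega$, we have
$$\|u\|_{H^4(\Omega')}\le C\big(\|u\|_{L^1(\Omega)}+\|G\|\big),\qquad \|G-\Delta^2u\|_{L^2(\Omega')}\le C\|u\|_{C^2}^2\|u\|_{H^4(\Omega')}.\tag{2.2}$$
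For the first estimate, apply interior elliptic estimates to $\Delta H=G-|A^\circ|^2H$ and then to the mean curvature equation, and interpolate. Both equations have Lipschitz leading coefficients. The second follows from
$$|G-\Delta^2u|\le C\big(|Du|^2|D^4u|+|Du||D^2u||D^3u|+|D^2u|^3\big).$$

The embedding $H^4\subset C^2$ is compact. So sequences with $\|G\|$ bounded and $|A|$ locally bounded subconverge locally in $C^2$ as proper immersions [La, Bre].

If only $\|G_j\|$ is bounded, (2.1) gives such convergence away from finitely many points. Where $|A|$ is unbounded, the usual point-picking argument gives $x_j$ and $\lambda_j\to0$ such that $(f_j-x_j)/\lambda_j$ converges to a nonflat properly immersed Willmore surface. We call it a *bubble*. It has $\int|A|^2<\infty$. In our applications the diameters do not tend to zero, so it has no compact components.

### 2.3. Transport

For a fixed domain $M'\subset M$ and a Lipschitz function $\zeta$ supported in $B_R$, the flow satisfies
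$$\frac d{dt}\int_{M'}\zeta\,d\mu=-\int_{M'}(\nu\cdot D\zeta-H\zeta)G\,d\mu,\qquad\Big|\frac d{dt}\int_{M'}\zeta\,d\mu\Big|\le C_R\|\zeta\|_{\rm Lip}\|G\|.\tag{2.3}$$

### 2.4. A monotonicity inequality

Let $\psi=\psi(|x|)\ge0$ vanish near $0$, and put $q=f\cdot\nu/|f|^2$. The first variation of area along $\psi x/|x|^2$ gives
$$\int\psi'\,\frac{|f^\top|^2}{|f|^3}\,d\mu=-\int\psi(2q^2+Hq)\,d\mu\le\frac18\int\psi H^2\,d\mu .\tag{2.4}$$
In a shell where $\psi$ rises from $0$ to $1$, a plane through the origin contributes $2\pi$ to the left side.

### 2.5. Fluxes

Let $Y=\iota f+v$, with $\iota\in\{0,1\}$ and $v$ constant, and put $w=Y\cdot\nu$. Then
$$\nabla w=-A(Y^\top),\qquad \Delta w+|A|^2w=-Y^\top\!\cdot\nabla H-\iota H,\qquad\operatorname{div}Y^\top=2\iota+Hw.$$
Thus $H(\Delta w+|A^\circ|^2w)=-\frac12\operatorname{div}(H^2Y^\top)$. Integrating by parts gives, for every $\chi\in C^\infty(M)$,
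$$\int \chi\, G\,Y\!\cdot\nu\,d\mu=\int H\Big[(Y\!\cdot\nu)\Delta\chi-2A(\nabla\chi,Y^\top)+\tfrac12H\,\nabla\chi\cdot Y^\top\Big]d\mu.\tag{2.5}$$
We write $\mathcal F_Y$ for the contribution of one annular sheet to the right side.

Fix a cutoff $\chi(r)\in[0,1]$, equal to $1$ for $r\le\frac12$ and to $0$ for $r\ge1$. On the graph of a function $u$ that is small in $C^2(\frac12\le r\le1)$,
$$\mathcal F_{e_3}=\int\Delta u\,\Delta\chi\,dy+O(\|u\|_{C^2}^3),\qquad \mathcal F_f=P(u)+O(\|u\|^3_{C^2}),\tag{2.6}$$
where
$$P(u)=\int\Delta u\,\big[(u-ru_r)\Delta\chi-2r\chi'u_{rr}+\tfrac12r\chi'\Delta u\big]dy.$$

Different Fourier modes do not interact in $P$. Let $u=U(r)\cos n\theta$ and $\Delta u=V(r)\cos n\theta$. One integration by parts gives
$$P(u)=-\int_0^{2\pi}\cos^2n\theta\,d\theta\int\chi'\,\big[rV'(U-rU')+r^2VU''-\tfrac12r^2V^2\big]dr .$$
Substitution gives, for affine $\ell$ and $p\in\mathbb R^2$,
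$$P\big(\ell+(p\cdot y)\log r\big)=2\pi|p|^2,\tag{2.7}$$
$$P\big(b\log r+hr^2+kr^2\log r+(m+ar^2)\cos2\theta\big)=-8\pi b(h+2k)-16\pi ma.\tag{2.8}$$
For the function in (2.8) we also have $\int\Delta u\,\Delta\chi=8\pi k$.

## 3. Necks cannot twist

Let $R\ge2\rho$, and let $\Sigma_0$ be a union of components of $\{|f|\le\rho\}$. Assume the following, with $\epsilon$ small.

> **(N)** $\partial\Sigma_0$ consists of closed curves, each of length at most $3\pi\rho$, on which $|f\cdot\nu|\le\epsilon\rho$. Moreover $|f||A|\le\epsilon$ on $\{\rho\le|f|\le R\}$.

Move $\partial\Sigma_0$ outwards by the field $\nabla|f|/|\nabla|f||^2$. Along a flow line, $|d(f\cdot\nu)/d|f||\le|f||A|$. So the bound $|f\cdot\nu|\le\epsilon|f|$ persists, and the curves sweep out annuli $N_1,\dots,N_n$ that reach $|f|=R$. Put
$$e(r)=r\max\{|A|:\ |f|=r\text{ on }N_1\cup\dots\cup N_n\}.$$
On the annuli,
$$|f\cdot\nu|\le\epsilon\rho+\int_\rho^{|f|}e(r)\,dr.\tag{3.1}$$

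Each level curve has geodesic curvature $O(\epsilon/r)$ in $\partial B_r$. By continuity in $r$, it stays $C^1$-close to a once-covered great circle. Thus, in each dyadic shell, each $N_i$ is a single-valued small graph over a plane through $0$. The number $n$ is bounded by §2.1.

**Proposition 4.** There are $\epsilon,C>0$ such that (N) implies
$$e(r)\le C\Big[(\rho/r)^{1/2}+\eta\,(r/R)^{1/2}\Big],\qquad\text{where }\ \eta=\max_{[R/2,R]}e+R^2\|G\|.$$

*Proof.* Let $\omega(r)$ be the bracket. Suppose there is a sequence with $\epsilon\to0$ and $\max e/\omega\to\infty$. Rescale so that the maximum is attained at $r=1$, and put $\alpha=e(1)\to0$. Then $R\ge2$ eventually, and
$$e(r)\le\alpha\max(r,1/r)^{1/2},\qquad \rho^{1/2}+\eta R^{-1/2}=o(\alpha),\qquad\|G\|=o(\alpha).$$
Let $R\to L\in[2,\infty]$.

On each fixed shell, the normal of $N_i$ oscillates by $O(\alpha)$, and $|f\cdot\nu|=O(\alpha)$ by (3.1). So there $N_i$ is the graph, over a plane through $0$, of a function with $C^2$ norm $O(\alpha)$.

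Divide these functions by $\alpha$. By (2.2), they converge in $C^2_{\rm loc}(0<|y|<L)$ to biharmonic functions $u_i$ with
$$r|D^2u_i|\le\max(r,1/r)^{1/2}.$$
Since $e(1)=\alpha$, at least one $u_i$ is not affine.

If $L<\infty$, then $\eta=o(\alpha)$. Every $u_i$ is then affine for $L/2<r<L$, hence everywhere by analyticity. This is a contradiction, so $L=\infty$.

The Fourier modes of a biharmonic function are combinations of integer powers of $r$, possibly multiplied by $\log r$. The growth bound leaves only
$$u_i=\ell_i+(p_i\cdot y)\log r,\qquad \ell_i\text{ affine}.$$

Apply (2.5) with $Y=f$. Take the cutoff to be $\chi(|y|)$ on each graph, $1$ further in and on $\Sigma_0$, and $0$ on the rest of $M$. On its support the area is bounded and $|f\cdot\nu|\le C\alpha$. So the left side is $O(\alpha\|G\|)=o(\alpha^2)$.

By (2.6) and (2.7), the right side is $2\pi\alpha^2\sum|p_i|^2+o(\alpha^2)$. Hence all $p_i$ vanish, a contradiction. ∎

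## 4. Proof of Theorem 1

Let $S_1,S_2$ be the unit spheres centred at $\pm\frac12e_3$. They cross transversally. Let $\mu_*$ be the sum of their area measures.

Choose a smooth $\psi\ge0$ with $\int\psi\,dx=1$, supported in the intersection of the two open balls. Choose a smooth vector field $Z$ with $\operatorname{div}Z=\psi$, and put $J(f)=\int Z\cdot\nu\,d\mu$. Embedded surfaces have $|J|\le1$ by the divergence theorem. Along the flow, $|J'|=|\int\psi G\,d\mu|\le C\|G\|$.

Fix a metric $d$ for weak convergence of Radon measures. Let $\mathcal U_\delta$ consist of the genus $g$ immersions that are invariant, up to reparametrisation, under rotation by $2\pi/(g+1)$ about the $z$-axis, and that satisfy
$$\mathcal W<8\pi+\delta,\qquad d(\mu,\mu_*)+|\mu(M)-8\pi|<\delta,\qquad J>\tfrac32 .$$
For $g=0$ there is no symmetry condition, and $\mathcal U_\delta$ is $C^2$-open. We show that $\mathcal U_\delta\ne\emptyset$, and that $T\le\tau$ on $\mathcal U_\delta$ when $\delta$ is small.

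**Step 1: initial data.** Cut off the ends $z=\pm\operatorname{arccosh}r$ of the catenoid by the factor $\chi(r/L)$. This costs energy $O(L^{-2}\log^2L)$. Both ends now lie in the plane $z=0$ for $r\ge L$.

Replace one end by $y\mapsto Q_{\beta(r)}(y,0)$, where $Q_\beta$ is the rotation by $\beta$ about $e_1$. Let $\beta$ pass from $0$ to any prescribed value while $\log r$ increases by $L$, with $r|\beta'|+r^2|\beta''|\le C/L$. Then $r|A|\le C/L$ in the transition region, so the cost is $O(1/L)$.

After a rotation, we have an oriented immersed cylinder of arbitrarily small energy. Outside a compact set it agrees with any two prescribed oriented planes through $0$.

Flatten $S_1$ and $S_2$ in small discs around $g+1$ equally spaced points of $S_1\cap S_2$. Insert tiny copies of this cylinder symmetrically, matching the outward normals. The resulting surfaces have genus $g$, and we can arrange $\mathcal W\to8\pi$, $\mu\to\mu_*$, $\mu(M)\to8\pi$ and $J\to2$. So $\mathcal U_\delta\neq\emptyset$.

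**Step 2: a good time.** Suppose $f_j\in\mathcal U_{\delta_j}$, $\delta_j\to0$ and $T(f_j)>\tau$. As long as $t\le\tau$ and $\mathcal W\ge8\pi$, we have $\int_0^t\|G\|^2\le2\delta_j$, and hence $J\ge\frac32-o(1)$. On the other hand, $J>1$ forces $\mathcal W\ge8\pi$. By continuity, both conditions hold on $[0,\tau]$.

Choose $t_j\le\tau$ with $\|G(t_j)\|^2\le2\delta_j/\tau$, and now write $f_j$ for the surface at time $t_j$. By (2.3),
$$\|G_j\|\to0,\qquad\mathcal W(f_j)\to8\pi,\qquad\mu_j\to\mu_*.$$
By §2.1 and connectedness, the surfaces stay in a bounded set.

**Step 3: the bubble.** Away from finitely many points, $f_j$ converges in $C^2$ to the two spheres, each with multiplicity one. The spheres carry $\mathcal W=8\pi$ and $\int|A|^2=16\pi$. So $H^2\mu_j$ does not concentrate, and the concentrated part of $|A|^2\mu_j$ has total mass $8\pi(g+1)$.

Blow up at maximum points $x_j\to p$ of $|A|$, with $\lambda_j=1/\max|A|$. The component $\mathcal B$ of the bubble through the base point is a nonflat complete minimal surface of finite total curvature. Its blow-down is a union of planes [Os], of total multiplicity $n$. Since $\mathcal B$ is not flat, $n\ge2$.

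Apply (2.4) centred at $x_j$, with a cutoff that rises at radius $K\lambda_j$ and falls at radius $\sigma$. Let $j\to\infty$, then $K\to\infty$ and $\sigma\to0$. We find that at least $n$ of the two spheres contain $p$. So $n=2$ and $p\in S_1\cap S_2$.

By symmetry there are $g+1$ disjoint copies of $\mathcal B$, so $\int_{\mathcal B}|A|^2\le8\pi$. By Osserman's classification [Os], $\mathcal B$ is a catenoid or Enneper's surface. The latter has $n=3$. So $\mathcal B$ is a catenoid, and its copies carry all the concentrated curvature.

**Step 4: contradiction.** It follows that the integral of $|A|^2$ over $B_{2R}(x_j)\setminus B_{K\lambda_j/2}(x_j)$ is as small as we like, for $K$ large, $R$ small and $j$ large. By (2.1), condition (N) holds for $f_j-x_j$ with $\rho=K\lambda_j$ and two annuli.

Let $L$ be large. By Proposition 4, the oscillation of $\nu$ on each annulus between the radii $L\rho$ and $R/L$ is at most
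$$C\int_{L\rho}^{R/L}e(r)\frac{dr}r+Ce(R/L)\le CL^{-1/2}.$$

Let $j\to\infty$ and then $L\to\infty$. At radius $L\rho$, both tangent planes tend to the plane orthogonal to the axis of the catenoid. At radius $R/L$, multiplicity one forces the two annuli to follow different spheres, so the tangent planes tend to $T_pS_1$ and $T_pS_2$. Thus $T_pS_1=T_pS_2$, which contradicts transversality. ∎

## 5. Symmetric necks

Call a surface or function *even* if it is invariant under $y_1\mapsto-y_1$ and under $y_2\mapsto-y_2$. In this section we consider a sequence of surfaces, with parameters $\lambda,\delta\to0$, such that:

- (N) holds with $\rho=K\lambda$ and $R=4$, where $K$ and the small $\epsilon$ are fixed;
- $\|G\|+\max_{[1/2,4]}e=O(\delta)$;
- the annulus $N_1$ is even, and nearly horizontal at its outer boundary.

In each shell, evenness forces $N_1$ to be close to a coordinate plane. By continuity this is always the horizontal plane. So $N_1$ contains the graph of an even function $u$ on $2K\lambda\le r\le3$.

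**Lemma 5.** For $8K\lambda\le r\le1$,
$$u=c+b\log(r/\lambda)+hr^2+kr^2\log r+(m+ar^2)\cos2\theta+w,\tag{5.1}$$
where
$$|w|+r|Dw|+r^2|D^2w|\le C(\lambda^{3/2}r^{-1/2}+\delta r^{5/2}).$$
The coefficients satisfy $c,b,m=O(\lambda)$ and $b,m,h,k,a=O(\delta+\lambda^{3/2})$.

*Proof.* Proposition 4 gives $r|D^2u|\le C\omega$, where $\omega=(\lambda/r)^{1/2}+\delta r^{1/2}$. Since $Du$ has mean zero on circles, $|Du|\le C\omega$. By (3.1), $|u-ru_r|\le Cr\omega$, and hence $|u|\le Cr\omega$.

Let $F=\Delta^2u$ on $4K\lambda\le r\le2$, and $F=0$ elsewhere. Rescaling (2.2) gives
$$r^3\|F\|_{L^2(r<|y|<2r)}\le C(\delta r^3+r\omega^3)\le C\lambda^{3/2}r^{-1/2}+C\delta r^{5/2}.$$
Split $F=F_1+F_2$ at the radius where the last two terms agree, so that $F_i$ is bounded by the $i$-th term alone.

Let $\Gamma(y)=|y|^2\log|y|/8\pi$. Solve $\Delta^2w_i=F_i$ by integrating $F_i(\xi)$ against $\Gamma(y-\xi)$ minus its Taylor polynomial of degree two. For $i=1$ expand at $\xi=0$, and for $i=2$ expand at $y=0$.

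For $i=2$, this kernel is $O(|y|^3/|\xi|)$ when $|\xi|\ge2|y|$, and $O\big(|y|^2(1+|\log(|\xi|/|y|)|)\big)$ otherwise. For $i=1$, exchange $y$ and $\xi$ in these bounds. Summing over dyadic annuli gives
$$|w_1|\le C\lambda^{3/2}r^{-1/2},\qquad|w_2|\le C\delta r^{5/2}.$$
Interior estimates give the corresponding bounds for two derivatives.

The function $v=u-w_1-w_2$ is even and biharmonic. It is $O(\lambda)$ on $4K\lambda\le r\le8K\lambda$. On $1\le r\le2$ it is a constant plus $O(\delta+\lambda^{3/2})$.

Its Fourier series consists of the six displayed terms in (5.1), terms of homogeneity at most $-2$, and terms of homogeneity at least $4$. Estimate the second group on the inner annulus and the third on the outer annulus. They sum to $O(\lambda^3r^{-2})$ and $O((\delta+\lambda^{3/2})r^4)$, with corresponding derivative bounds, and can be absorbed into $w$. Projecting onto the modes $1$ and $\cos2\theta$ on the two annuli bounds the six coefficients. ∎

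Suppose in addition that $u(\lambda\,\cdot)/\lambda\to u_*$ locally uniformly for large $r$. Let $(c_*,b_*,m_*)=\lim(c,b,m)/\lambda$. Then (5.1) gives
$$u_*=c_*+b_*\log r+m_*\cos2\theta+O(r^{-1/2}).\tag{5.2}$$
If $(b_*,m_*)\ne0$, the coefficient bounds force $\lambda=O(\delta)$.

**Proposition 6.**

(a) If $N_1$ is the only annulus, $b_*=0$ and $m_*\ne0$, then $a=o(\delta)$.

(b) If there are exactly two annuli, exchanged by $z\mapsto-z$, and $b_*\neq0$, then $k=o(\delta)$.

*Proof.* In both cases $\lambda=O(\delta)$. Put $s=\lambda^{1/2}\delta^{-1/3}$ and $z_s=c+b\log(s/\lambda)$. Then $s\to0$ and $\lambda/s=\delta^{2/3}s\to0$.

On $\frac12\le r\le1$, the function $(u(s\,\cdot)-z_s)/s$ is a function of the form (2.8) plus an error of $C^2$ norm $O(\delta s^{3/2})$. The main part has $C^2$ norm $O(\beta)$, where $\beta=(\lambda/s)|\log s|$. We have
$$\beta\,\delta s^{3/2}+\beta^3=o(\lambda\delta),\qquad \beta^3/s=O(\delta s^{1/2}).$$
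Therefore, with the cutoff $\chi(r/s)$, the fluxes through $N_1$ are
$$\mathcal F_{e_3}=8\pi k+O(\delta s^{1/2}),$$
$$\mathcal F_{f-z_se_3}=-8\pi b(h+k\log s+2k)-16\pi ma+o(\lambda\delta).$$
Extend the cutoff to $M$ as in Proposition 4. Its support has area $O(s^2)$.

(a) Identity (2.5) with $Y=e_3$ gives $\mathcal F_{e_3}=O(\delta s)$. So $k=O(\delta s^{1/2})$, and $h+k\log s+2k=O(\delta)$.

On the graph, for $r\le s$, (5.1) gives $|(f-z_se_3)\cdot\nu|\le C\lambda|\log r|$. The remaining core has area $O(\lambda^2)$, and there the same quantity is $O(\lambda|\log\lambda|)$. So (2.5) gives
$$\mathcal F_{f-z_se_3}=O(\delta\lambda s|\log s|)=o(\lambda\delta).$$
Since $b=o(\lambda)$, we get $ma=o(\lambda\delta)$. Hence $a=o(\delta)$.

(b) The two annuli have the same flux $\mathcal F_f$. On the support of the cutoff, $|f\cdot\nu|\le C\lambda|\log\lambda|$. So (2.5) gives $\mathcal F_f=o(\lambda\delta|\log\lambda|)$. On the other hand,
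$$\mathcal F_f=\mathcal F_{f-z_se_3}+z_s\mathcal F_{e_3}=8\pi bk|\log\lambda|+o(\lambda\delta|\log\lambda|).$$
Hence $k=o(\delta)$. ∎

## 6. The linearised flow

Let $f_j$ be Willmore flows on $[0,\tau]$, and let $\delta_j\to0$. Let $M'$ be either $M$, or one half of a surface that is symmetric under $z\mapsto-z$. Write $\mu_j'$ for the area measure of $M'$, and $dy$ for area on the plane $z=0$. Assume
$$\int_0^\tau\|G_j\|^2dt\le\Lambda\delta_j^2.\tag{6.1}$$
Assume also that at $t=0$, for every $R$ and some $u_0\in C_c^\infty(\mathbb R^2)$,
$$\mu_j'\to dy,\qquad\int_{B_R}|z|\,d\mu_j'\le C_R\delta_j,\qquad\delta_j^{-1}z\,\mu_j'\to u_0\,dy.\tag{6.2}$$
By (2.3), the first two properties in (6.2) hold uniformly in $t$. The surfaces therefore converge to the plane locally in Hausdorff distance, uniformly in $t$.

Call $t$ *good* for a subsequence if $\|G_j(t)\|=O(\delta_j)$ along it. By Fatou's lemma, almost every $t$ is good for some subsequence. Our last assumption is:

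> **(G)** If $t$ is good for a subsequence, then along it, locally in $\mathbb R^3\setminus\{0\}$, $f_j(M',t)$ is eventually a single graph $u_j$, with $u_j\to0$ in $C^2$.

**Lemma 7.** After passing to a subsequence, there is $u\in H^1(0,\tau;L^2(\mathbb R^2))$ with $u(0)=u_0$, with $\iint u_t^2\le\Lambda$, and with
$$u_t+\Delta^2u=0\quad\text{on }\mathbb R^2\setminus\{0\},\text{ for a.e. }t.$$
If $t$ is good for a further subsequence, then along it $u_j/\delta_j\to u(t)$ in $C^2_{\rm loc}(\mathbb R^2\setminus\{0\})$.

*Proof.* By Cauchy–Schwarz, the measures $-\delta_j^{-1}G_j\nu_3\,d\mu_j'\,dt$ subconverge to $v\,dy\,dt$, with $\iint v^2\le\Lambda$. Set $u(t)=u_0+\int_0^tv$.

Apply (2.3) to the test function $z\zeta$. Since $z\to0$ uniformly on the part of the surface in $\operatorname{spt}\zeta$, we obtain $\delta_j^{-1}z\,\mu_j'(t)\to u(t)\,dy$ for every $t$. At a good time, (2.2) bounds $u_j/\delta_j$ in $H^4_{\rm loc}$. This proves the last assertion.

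Now let $\zeta\in C_c^\infty(\mathbb R^3\setminus\{0\})$, and put
$$D_j(t)=\delta_j^{-1}\int\zeta G_j\nu_3\,d\mu_j'-\int u(t)\,\Delta_y^2\zeta(y,0)\,dy.$$
By (2.2), $D_j(t)\mathbf 1_{\{\|G_j(t)\|\le L\delta_j\}}\to0$ for all $t$ and $L$. The set of $t$ with $\|G_j(t)\|>L\delta_j$ has measure at most $\Lambda/L^2$. So $D_j\to0$ in measure. Since $D_j$ is bounded in $L^2(0,\tau)$, it tends to zero in $L^1$. Thus $v=-\Delta^2u$ away from the origin. ∎

## 7. Proof of Theorem 2

We begin with an obstruction for the linear equation.

**Lemma 8.** There is an even $u_0\in C_c^\infty(\mathbb R^2\setminus\{0\})$ such that for every $\Lambda$ there is $\tau$ with the following property. No function $u$ as in Lemma 7 satisfies, for a.e. $t\in(0,\tau)$,
$$\frac1\pi\int_0^{2\pi}u(t)\cos2\theta\,d\theta=m(t)+O(r^{5/2})\ \text{ as }r\to0,\qquad m(t)\ge0.\tag{7.1}$$
The implied constant may depend on $t$.

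*Proof.* Let $E=-\frac1{2\pi}\operatorname{kei}r$ be the fundamental solution of $\Delta^2+1$. It decays exponentially, together with its derivatives. It has the form $p(r^2)+q(r^4)\,r^2\log r$, with $p,q$ entire.

Put $\Phi=\pm(\partial_1^2-\partial_2^2)E$. This is a nonzero radial function times $\cos2\theta$, and $\Delta^2\Phi=-\Phi$ away from $0$. Near $0$,
$$\Phi=(\alpha_0+\alpha_1r^2+O(r^3))\cos2\theta,$$
with corresponding bounds for derivatives.

Let $\psi_\sigma=1-\chi(r/\sigma)$ and $I(t)=\int u\Phi\,dy$. For a.e. $t$,
$$I'=-\lim_{\sigma\to0}\int u\,\Delta^2(\psi_\sigma\Phi)=I-\lim_{\sigma\to0}\int u\,[\Delta^2,\psi_\sigma]\Phi .$$
The commutator is supported in $\sigma/2\le r\le\sigma$, where it equals
$$\alpha_0\Delta^2(\psi_\sigma\cos2\theta)+\alpha_1\Delta^2(\psi_\sigma r^2\cos2\theta)+O(\sigma^{-1})\cos2\theta.$$
The last term and the remainder in (7.1) contribute $O(\sigma^{1/2})$ to the integral.

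Since $\cos2\theta$ is biharmonic, its integrals against the first two terms do not depend on $\sigma$. The first of these integrals also scales like $\sigma^{-2}$, so it vanishes. Hence
$$I'=I+\kappa\, m(t),$$
where the constant $\kappa$ depends only on $\Phi$ and changes sign with it.

Choose the sign of $\Phi$ so that $\kappa\ge0$, and choose $u_0$ with $I(0)=1$. Then $I(\tau)\ge e^\tau$. But also $I(\tau)\le1+\|\Phi\|_{L^2}\sqrt{\Lambda\tau}$. These bounds are incompatible for large $\tau$. ∎

**Step 1: initial data.** Project the Clifford torus stereographically from one of its points. The image is
$$\mathcal C(\alpha,\beta)=\frac{(\sqrt2\sin\alpha,\ \sqrt2\sin\beta,\ \cos\beta-\cos\alpha)}{2-\cos\alpha-\cos\beta}.$$
This surface is even and embedded, with $\mathcal W=2\pi^2-4\pi$. Its end is the graph of a function whose $n$-th derivatives are $O(r^{-n})$ for all $n\ge0$.

It meets the $z$-axis at $P_1=e_3$, $P_2=-e_3$ and $0$. It contains the line through $P_1$ parallel to $e_1$, and the line through $P_2$ parallel to $e_2$.

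Scale $\mathcal C$ by $\delta^2$. Multiply the graph function of the end by $\chi(r/r_0)$, where $u_0=0$ for $r\le r_0$, and add $\delta u_0$. The result is embedded and equals the plane outside a compact set. Its energy is at most $2\pi^2-4\pi+C_0\delta^2$.

Now apply the Möbius map
$$x\mapsto\frac{x+\gamma|x|^2e_3}{1+2\gamma z+\gamma^2|x|^2},$$
with $\gamma>0$ so small that this map is $\delta^2$-close to the identity in $C^2(B_{1/\delta})$. Add the point $P_0=e_3/\gamma$. We obtain a smooth even embedded torus $f^\delta$ with $\mathcal W\le2\pi^2+C_0\delta^2$. It satisfies (6.2) with $M'=M$.

For small $\delta$ the energy is below $8\pi$, so the flow stays embedded. Since $\mathcal W\ge2\pi^2$ for tori [MN], (6.1) holds with $\Lambda=2C_0$ on any interval of existence.

Take $\tau$ from Lemma 8. We claim that $T(f^\delta)\le\tau$ for small $\delta$. Suppose this fails along a sequence $\delta_j\to0$.

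**Step 2: a preserved sign.** Regard $P_0,P_1,P_2$ as points of $M$. By symmetry their images stay on the axis. By uniform Hausdorff convergence and continuity in $t$, the images of $P_1,P_2$ tend to $0$ and the image of $P_0$ tends to infinity, uniformly in $t$. Embeddedness gives
$$z(f_j(P_1,t))>z(f_j(P_2,t))\quad\text{for all }t.\tag{7.2}$$
A curve fixed by one reflection joins $P_1$ to $P_0$ inside $\{y_2=0\}$. A curve fixed by the other joins $P_2$ to $P_0$ inside $\{y_1=0\}$.

**Step 3: the bubble at a good time.** Fix a good time. The curvature is unbounded near $0$. Otherwise the surface would be a single graph there and would meet the axis only once. Let $\mathcal B$ be a bubble at $0$.

Invert $\mathcal B$ and the rescaled tori at a point off $\mathcal B$. The inverted tori subconverge to a varifold with energy at most $2\pi^2$. By the Li–Yau inequality for varifolds [KS3, Appendix], its density is everywhere below $2$. It is therefore a compact embedded Willmore surface of multiplicity one, with $\int|A|^2<\infty$ and at most one singular point, of density below $2$. By [KS3, §4], such a surface is smooth.

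It is connected, because its energy is below $8\pi$. It is not a round sphere, because $\mathcal B$ is not flat. Willmore spheres have energy in $4\pi\mathbb N$ [Bry], so it has positive genus. By the equality case of [MN], it is a Möbius image of the Clifford torus.

So $\mathcal B$ has one planar end, $\mathcal W(\mathcal B)=2\pi^2-4\pi$, and
$$\int_{\mathcal B}|A^\circ|^2=4\pi^2=\lim\int_M|A_j^\circ|^2.$$
There is no room for a second copy of $\mathcal B$. By evenness, the blow-up centres therefore lie within $O(\lambda_j)$ of the axis. We may take them to be points $z_je_3\to0$, and then $\mathcal B$ is even.

Apply (2.4) in a large shell where the convergence to the plane is $C^2$. It shows that the energy outside any fixed ball $B_R$ is at least $4\pi-o(1)$. Thus $\mathcal B$ accounts for all of $\int H^2$ and $\int|A^\circ|^2$ in $B_R$:
$$\lim_{K\to\infty}\limsup_{j\to\infty}\int_{B_R\setminus B_{K\lambda_j}(z_je_3)}|A|^2\,d\mu_j=0.$$

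With (2.1) and multiplicity one, this proves (G). Together with (2.2), it also shows that the hypotheses of §5 hold for $f_j-z_je_3$, with a single annulus $N_1$.

There is no other component in $B_4(z_je_3)$, since it would have to reach the boundary sphere. The annulus misses the axis. So $P_1$ and $P_2$ converge, after rescaling, to points $P_1^*,P_2^*\in\mathcal B$. They are distinct, because the convergence has multiplicity one and the axis is normal to $\mathcal B$. By (7.2), $z(P_1^*)>z(P_2^*)$.

**Step 4: the end of the bubble.** A Möbius map of $S^3$ that preserves the Clifford torus permutes its mean curvature spheres. These are great spheres whose normals span $\mathbb R^4$, so the map is an isometry.

A hyperplane reflection that preserves the torus preserves the form $x_1^2+x_2^2-x_3^2-x_4^2$. Its normal therefore lies in the $x_1x_2$-plane or the $x_3x_4$-plane. So its fixed set on the torus consists of two disjoint round circles.

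Hence the unbounded limits of the two curves in Step 2 are straight lines through $P_1^*$ and $P_2^*$. They are horizontal, since they are tangent to $\mathcal B$ at points of the axis. Evaluating (5.2) along them gives
$$b_*=0,\qquad 2m_*=z(P_1^*)-z(P_2^*)>0.$$

**Step 5: conclusion.** By Proposition 6(a), $a=o(\delta_j)$. Also $m>0$ and $\lambda_j=O(\delta_j)$. Divide the $\cos2\theta$ component of (5.1) by $\delta_j$ and pass to the limit. The function $u$ of Lemma 7 then satisfies (7.1) for a.e. $t$. This contradicts Lemma 8. ∎

## 8. Proof of Theorem 3

We use surfaces of revolution that are symmetric under $z\mapsto-z$. One half $M'$ is generated by a curve $(r(l),z(l))$, $l\ge0$, with
$$(r',z')=(\cos\phi,\sin\phi),\qquad z(0)=0,\qquad\phi(0)=\pi/2.$$
We call $\lambda=r(0)$ the *waist*. The other endpoint of the curve is a pole for a sphere, and lies in $\{z=0\}$ for a torus.

Let $M_l$ be the part of $M$ generated by $[0,l]$ and its mirror image. The Gauss curvature is $-r''/r$, so
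$$\int_{M_l}|A^\circ|^2=\tfrac12\int_{M_l}H^2+8\pi\cos\phi(l).\tag{8.1}$$

For a torus, apply (8.1) also to the inverted surface $f/|f|^2$, starting from the other endpoint. Its tangent angle is $\phi^*=2\arctan(z/r)-\phi$. Adding the two identities gives, for $l_1\le l_2$,
$$\mathcal W\ge4\pi\cos\phi(l_1)+4\pi\cos\phi^*(l_2)+\tfrac14\int_{M_{l_1}}H^2.\tag{8.2}$$
For a sphere, (8.2) holds with $\cos\phi^*$ replaced by $1$.

**Lemma 9.** Consider a sequence of such surfaces with $\mu_j'\to dy$.

(a) No subsequence has an endpoint of the curve at a fixed distance $\eta\in(0,\infty)$ from the origin.

Assume in addition that $\lambda_j\to0$, that the other endpoint tends to infinity, and that $\mathcal W\le8\pi+o(1)$. Then:

(b) The curves, rescaled by $1/\lambda_j$, converge in $C^1_{\rm loc}$ to the profile $z=\operatorname{arccosh}r$ of the catenoid.

(c) For each $R$, $\int_{B_R\setminus B_{K\lambda_j}}|A|^2\to0$ as $j\to\infty$ and then $K\to\infty$. Locally away from $0$, $M'$ is a single graph, and $\cos\phi\to1$ uniformly on it.

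(d) For large $j$, $\mathcal W\ge8\pi-C\big(\int_{B_6}|z|\,d\mu'\big)^2$, with an absolute constant $C$.

*Proof.* (a) By Hausdorff convergence, the curve comes close to every point of the ray $\{z=0\}$, and on bounded sets it stays close to that ray. Starting at distance $\eta$, it must therefore cross one of the shells $\eta/2\le|x|\le\eta$ and $\eta\le|x|\le2\eta$ twice. This contradicts multiplicity one.

(b) Let $l_R$ be the first parameter with $r=R$. It exists, and $z=o(1)$ on $[0,l_R]$. We have
$$\int_0^{l_R}r\,dl\le\tfrac12R^2+o(1),\qquad\int_0^{l_R}r\cos\phi\,dl=\tfrac12(R^2-\lambda_j^2).$$
Hence $\int_0^{l_R}r(1-\cos\phi)\,dl\to0$ for every $R$.

So we can choose $l_1=l_2\in[l_R,l_{R+1}]$ with $r\ge R$ and $\cos\phi\to1$. Then also $\cos\phi^*\to1$, and (8.2) gives $\int_{M_{l_R}}H^2\to0$. This integral is scale invariant. Claim (b) now follows from the equation $\phi'=H-\sin\phi/r$.

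(c) The arc $[0,l_{R+1}]$ carries all the limiting mass in $B_{R+1}$, so the rest of the curve cannot return to $B_R$. By (8.1) and (b),
$$\int_{M_{l_{R+1}}\setminus M_{K\lambda_j}}|A|^2\le o(1)+8\pi\Big(1-\frac K{\sqrt{1+K^2}}\Big).$$
This is the first assertion. Away from the axis, both $\int\phi'^2\,dl$ and $\int(1-\cos\phi)\,dl$ tend to zero locally. This gives the second assertion.

(d) Put $q=\int_{B_6}|z|\,d\mu'$. The graph over $[2,3]$ contains two points at horizontal distance at least $\frac12$ with $|z|\le Cq$. By the mean value theorem, $\cos\phi(l_1)\ge1-Cq^2$ at some point between them.

Apply the same argument to the inversion of the graph over $[4,5]$. It gives $l_2>l_1$ with $\cos\phi^*(l_2)\ge1-Cq^2$. Now use (8.2). ∎

**Step 1: initial data.** The kernel of $e^{-\Delta^2}$ on $\mathbb R^2$ is radial and has vanishing second moment. So it is negative on some annulus. Choose a radial $u_0\ge0$ in $C_c^\infty(\{r>r_0\})$, for some $r_0>0$, with
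$$(e^{-\Delta^2}u_0)(0)<0.\tag{8.3}$$
For $\delta^2\le r\le L=1/\delta$, take the profile
$$z=\chi(r/r_0)\,\delta^2\operatorname{arccosh}(r/\delta^2)+(1-\chi(r/r_0))\,\delta^2+\delta u_0 .$$
Close it up in one of two ways.

- *Sphere.* On $L\le r\le2L$, interpolate to the round sphere of radius $\delta^{-2}$ that rests on the plane $z=\delta^2$. Follow this sphere to its top pole.
- *Torus.* On $L\le r\le2L$, interpolate to the ray $z=\delta^3r$. Follow the ray to $|x|=3L$. Continue with the inversion, in the sphere $|x|=3L$, of the curve constructed so far.

In both cases the curve is simple and its interior lies in $\{z>0\}$. Reflection gives a smooth embedded surface that satisfies (6.2). Its energy is at most $8\pi+C\delta^2$. For the torus, this follows from (8.1) and inversion invariance.

We claim that $T\le2$ for small $\delta$. Suppose this fails along a sequence $\delta_j\to0$.

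**Step 2: the dissipation bound.** Put $q(t)=\delta+\int_0^t\|G\|$. Let $t_j\le2$ be the largest time with $q\le\sqrt\delta$. By (2.3), uniformly on $[0,t_j]$,
$$\mu'\to dy,\qquad\int_{B_6}|z|\,d\mu'\le Cq(t).$$

By Lemma 9(a) and continuity in $t$, the waist tends to $0$ and the other endpoint tends to infinity, uniformly on $[0,t_j]$. Lemma 9(d) now gives
$$\int_0^t\|G\|^2=2\big(\mathcal W(0)-\mathcal W(t)\big)\le Cq(t)^2 .$$

Hence $q(t)-q(t')\le C\sqrt{t-t'}\,q(t)$ for $t'\le t\le t_j$. So $q$ at most doubles on time intervals of a fixed length, and $q\le C\delta$ on $[0,t_j]$. Therefore $t_j=2$ for large $j$, and (6.1) holds with $\tau=2$.

Condition (G) follows from Lemma 9(c) and (2.1). Let $u$ be the limit given by Lemma 7.

**Step 3: conclusion.** Fix a good time. By Lemma 9, (2.1) and (2.2), the hypotheses of §5 hold with two mirror-image annuli and $u_*=\operatorname{arccosh}r$. So $b/\lambda\to1$. Rotational symmetry gives $m=a=0$, and Proposition 6(b) gives $k=o(\delta)$.

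Evaluating (5.1) at $r=1$ gives $c+b|\log\lambda|=O(\delta)$. Since $c=O(\lambda)$, it follows that $\lambda|\log\lambda|=O(\delta)$. In particular $b,c=o(\delta)$. Dividing (5.1) by $\delta$ and passing to the limit, we get
$$u(t)=c(t)+h(t)r^2+O(r^{5/2}),\qquad c(t)=\lim\frac{b|\log\lambda|}\delta\ge0.$$

This expansion makes the singularity at $0$ removable. Indeed, inserting the cutoff $1-\chi(r/\sigma)$ into a test function produces an error $O(\sigma^{1/2})$. So $u_t+\Delta^2u=0$ on all of $\mathbb R^2$, and the Fourier transform gives $u(t)=e^{-t\Delta^2}u_0$.

Thus $(e^{-t\Delta^2}u_0)(0)=c(t)\ge0$ for a.e. $t\in(0,2)$. By continuity this also holds at $t=1$, which contradicts (8.3). ∎
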